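\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.5cm,right=2.5cm,top=3cm,bottom=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{corr}{Corollary}[section]
\newtheorem{defn}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\dd}[1]{\sqrt{-1}\partial #1\wedge\bar\partial #1}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\ric}{\mathrm{Ric}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ep}{\epsilon}
\newcommand{\na}{\nabla}
\newcommand{\cT}{\mathcal T}
\newcommand{\cM}{\mathcal M}
\newcommand{\cB}{\mathcal B}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}
\title{Collapsing of the K\"ahler-Ricci flow on klt pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
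We determine the Gromov-Hausdorff limit of the K\"ahler-Ricci flow on an arbitrary projective klt pair, at a finite maximal time and, when the log canonical class is semi-ample, at infinite time. The limit is the base of the associated contraction, with its analytic topology and with the intrinsic distance of the limiting current. As an application, we prove the Gromov-Hausdorff convergence conjectured by Song and Tian for the last stage of the analytic minimal model program, for every projective manifold which is uniruled or has a good minimal model.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The K\"ahler-Ricci flow is expected to be a metric form of the minimal model program. In \cite{ST2}, Song and Tian constructed the flow on projective varieties with log terminal singularities, continued it through divisorial contractions and flips, and conjectured how it ends \cite[Section 6.2]{ST2}. If the canonical class is not pseudo-effective, the flow should collapse in finite time onto the base of a Fano fibration. Otherwise it should reach a minimal model and, after normalization, converge in infinite time to the canonical model with the twisted K\"ahler-Einstein metric of \cite{ST1}. Both limits are meant in the Gromov-Hausdorff sense. The same picture is expected for pairs. Here the basic example is the flow with cone singularities, whose short time existence is due to Chen and Wang \cite{CW} for a smooth divisor and to Guo and Song \cite{GS} for a divisor with simple normal crossings.

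On smooth manifolds both endings have recently been understood. At infinite time, after partial results including \cite{STZ}, Lee, Tosatti and Zhang \cite{LTZ} proved convergence to the completion of the twisted K\"ahler-Einstein metric; for the topology of this completion see \cite{Sz}. At finite time, after the study of special fibrations as in \cite{SSW}, Jian and Song \cite{JS} deduced from their Type I estimate for the scalar curvature that the flow converges to a space homeomorphic to the base. Li and Zhang \cite[Theorem A.1]{LZ} identified the limiting distance when the volume does not collapse. However, from dimension three on, the last variety of the minimal model program is in general singular, even if the first one is smooth, and these theorems do not apply to it. Their proofs use Perelman's monotonicity formulas on a compact manifold, and passing to a resolution creates Ricci curvature of the wrong sign along the exceptional divisors. On singular minimal models, convergence as currents was proved in \cite{EGZ2}. In this paper we establish both endings for all projective klt pairs, and we identify the limiting distance in every case.

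\smallskip

Let $(X,B)$ be a projective klt pair of dimension $n\ge2$, where $B$ is an effective $\mathbb R$-divisor, and let $U=X_{\rm reg}\backslash\mathrm{Supp}\,B$. A smooth hermitian metric on $K_X+B$ defines an {\em adapted measure} $\mu$. It is a smooth volume form on $U$, it has $L^p$ density on a resolution for some $p>1$, and $\chi=\ddb\log\mu$ extends to a smooth form on $X$. Let $\theta_0$ be a K\"ahler form in the class of an ample $\mathbb R$-divisor, let $\theta_t=\theta_0+t\chi$, and let $T\in(0,\infty]$ be the supremum of the times at which $[\theta_t]$ is ample.

\begin{defn}\label{defn:flow}
A K\"ahler-Ricci flow on $(X,B)$ is a family of K\"ahler metrics $\omega_t=\theta_t+\ddb\varphi_t$ on $U$ such that $\varphi$ is smooth on $U\times(0,T)$, is bounded on $U\times[a,b]$ for all $[a,b]\subset(0,T)$, and satisfies
\begin{equation}\label{eqn:MA}
\dot\varphi=\log\frac{(\theta_t+\ddb\varphi)^n}{\mu}.
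\end{equation}
\end{defn}

This is the equation $\partial_t\omega=-\ric(\omega)+2\pi[B]$. It has a unique solution for every continuous $\theta_0$-psh initial potential \cite{ST2,BG}. We write $g_t=2\omega_t(\cdot,J\cdot)$, and $d_t$ for the path distance of $(U,g_t)$. We will see in Corollary \ref{cor:regular} that $d_t$ extends to a distance on $X$ inducing the analytic topology.

If $T<\infty$, the base point free theorem gives a morphism $\pi:X\to Y$ with connected fibres onto a normal projective variety, and we choose $\mu$ so that $\theta_T=\pi^*\theta_Y$ for a K\"ahler form $\theta_Y$. If $T=\infty$, we assume that $K_X+B$ is semi-ample, we let $\pi:X\to Y$ be the morphism onto the log canonical model, and we choose $\mu$ so that $\chi=\pi^*\theta_Y$. In both cases $\theta_t$ is K\"ahler for $t<T$. We put $m=\dim Y$.

\begin{defn}\label{defn:distance}
Let $\omega_Y$ be a closed positive $(1,1)$-current on $Y$ with bounded potentials. A function $\rho\in C^0(Y)\cap W^{1,2}_{loc}(Y_{\rm reg})$ is admissible if $\dd\rho\le\omega_Y$ on $Y_{\rm reg}$. The intrinsic distance of $\omega_Y$ is
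$$d_{\omega_Y}(y,y')=\sup\{\rho(y')-\rho(y)~|~\rho\text{ is admissible}\}.$$
\end{defn}

Our first main result concerns a finite maximal time.

\begin{theorem}\label{thm:1}
Let $\omega_t$ be a K\"ahler-Ricci flow on a projective klt pair $(X,B)$ with $T<\infty$. As $t\to T$, $\varphi_t$ converges uniformly to $\pi^*\varphi_Y$, where $\varphi_Y$ is continuous and $\omega_Y=\theta_Y+\ddb\varphi_Y$ is a K\"ahler current. The function $d_{\omega_Y}$ is a distance inducing the analytic topology of $Y$, and
$$\lim_{t\to T}\ \sup_{x,x'\in X}\big|d_t(x,x')-d_{\omega_Y}(\pi(x),\pi(x'))\big|=0.$$
In particular $(X,d_t)$ converges to $(Y,d_{\omega_Y})$ in the Gromov-Hausdorff topology.
\end{theorem}

\begin{remark}
The case of main interest is $m<n$, although the proof does not use this. For $0<m<n$, the description of the limiting distance in terms of the limiting current appears to be new in general even when $X$ is smooth and $B=0$. We do not prove that $\omega_Y$ is smooth on a Zariski open set, which is also part of the picture in \cite{ST2}, and we neither use nor prove a Type I estimate.
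\end{remark}

When $T=\infty$, the twisted K\"ahler-Einstein current $\omega_Y=\theta_Y+\ddb\varphi_Y$ is defined by the unique continuous solution of
\begin{equation}\label{eqn:tKE}
c_0(\theta_Y+\ddb\varphi_Y)^m=e^{\varphi_Y}\pi_*\mu,\qquad c_0=\binom nm\int_{X_y}\theta_0^{n-m},
\end{equation}
where $X_y$ is a general fibre. Our second main result is the following.

\begin{theorem}\label{thm:2}
Let $\omega_t$ be a K\"ahler-Ricci flow on a projective klt pair $(X,B)$ with $K_X+B$ semi-ample. Then $d_{\omega_Y}$ is a distance inducing the analytic topology of the log canonical model $Y$, and
$$\lim_{t\to\infty}\ \sup_{x,x'\in X}\big|t^{-1/2}d_t(x,x')-d_{\omega_Y}(\pi(x),\pi(x'))\big|=0.$$
Moreover, $\omega_Y$ is a smooth K\"ahler metric on a Zariski open set $Y^\circ$, and $(Y,d_{\omega_Y})$ is the metric completion of $(Y^\circ,2\omega_Y(\cdot,J\cdot))$.
\end{theorem}

For $X$ smooth and $B=\sum_j(1-\beta_j)D_j$ with simple normal crossings, the two theorems describe the limit of the maximal continuation of the conical flow of \cite{GS}, for all angles $\beta_j\in(0,1)$. They also give the last stage of the analytic minimal model program.

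\begin{corr}\label{cor:MMP}
Let $X$ be a projective manifold, or a $\mathbb Q$-factorial projective variety with log terminal singularities. Let $\omega_t$ be the K\"ahler-Ricci flow with surgeries of \cite{ST2}, which follows the minimal model program with scaling of the initial class.
\begin{enumerate}
\item If $K_X$ is not pseudo-effective, then after finitely many surgeries the flow converges at a finite time, in the Gromov-Hausdorff topology, to the base of a Fano fibration with the intrinsic distance of the limiting current.
\item If $X$ has a good minimal model, then after finitely many surgeries $t^{-1}\omega_t$ converges as $t\to\infty$, in the Gromov-Hausdorff topology, to the canonical model with its twisted K\"ahler-Einstein distance.
\end{enumerate}
In dimensions two and three, one of these cases always occurs.
\end{corr}

The proof has three parts. In Section \ref{sec:grad} we show that the heat flow contracts gradients in spite of the singularities. We replace the flow by its implicit time discretization, which is Rubinstein's Ricci iteration \cite{Ru}. Each step has Ricci curvature bounded below, so the recent RCD theorem of Guo, Song and Sturm \cite{GSS} can be used. In Section \ref{sec:cont} we prove that the distances are equicontinuous over $Y$. A Bergman kernel decays exponentially in the distance between two heat kernels, while the klt condition bounds it from below on the diagonal of $Y$. In Section \ref{sec:dist} we exclude short paths which exist before the final time but are invisible to $\omega_Y$. Along an almost minimizing path the flow almost splits off a complex line. A short path would produce a nonnegative function with uniformly negative Laplacian on that line, which is impossible.

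Several ingredients are adapted from earlier work. Sobolev inequalities were obtained from auxiliary Monge-Amp\`ere equations in \cite{GPSS,GT}. Distances were estimated from potentials by a Morrey argument in \cite{Li}, and the inequality in Definition \ref{defn:distance} is the one defining the complex Sobolev space of \cite{DS}. Exponential decay of Bergman kernels is classical (see \cite{Del}); we use the Combes-Thomas method. Almost splitting functions come from \cite{CC}, and from \cite{Ba,HJ} for Ricci and K\"ahler-Ricci flows.

\section{Preliminaries}

In this section we fix the notations, and prove the basic estimates for the potentials and the heat kernel.

\subsection{Notations}
With our normalization, $\partial_tg=-2\ric(g)$, $\Delta=\tr_\omega\ddb$, and the scalar curvature is $R=-\ddot\varphi$. A function satisfies $|\na\rho|\le1$ if and only if $\dd\rho\le\omega$. We write $\Box=\partial_t-\Delta$ and often omit $\pi^*$. Differential inequalities are understood in the sense of distributions on $U$. Subvarieties are removable for bounded $W^{1,2}$ functions, so by restricting to the set where $\pi$ is a submersion we see that $\rho\in C^0(Y)$ is admissible if and only if $\dd\rho\le\omega_Y$ holds on $U$.

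We will use the following facts from pluripotential theory. All K\"ahler classes below are classes of ample $\mathbb R$-divisors.
\begin{enumerate}
\item[(P1)] Suppose $0\le\theta\le C_0\theta_0$ is closed, $V=\int\theta^n>0$, $F\ge0$, $\int F\mu=1$ and $\int F^2\mu\le C_0$. Then $(\theta+\ddb\psi)^n=VF\mu$ has a bounded solution, whose oscillation is bounded in terms of $C_0,\theta_0,\mu$ only (\cite{EGZ1}, \cite[Theorem A]{DGG}).
\item[(P2)] If $\theta$ is K\"ahler, every $\theta$-psh function is a decreasing limit of smooth ones. Consequently the Monge-Amp\`ere equation with an $L^p$ density, $p>1$, has a continuous solution, with or without a factor $e^{c\psi}$, $c>0$ \cite{CGZ,EGZ1}. If the right hand side is $e^{c\psi-\psi'}\mu$ with $c\ge0$, and $\psi'$ is bounded, quasi-psh and smooth on $U$, then the solution is smooth on $U$ \cite[Appendix B]{BBEGZ}.
\item[(P3)] If $\psi$ is bounded and $\theta$-psh, $\omega$ is a smooth K\"ahler metric and $(\theta+\ddb\psi)^n\ge F\omega^n$, then $\tr_\omega(\theta+\ddb\psi)\ge nF^{1/n}\ge n+\log F$ \cite{Di}.
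\end{enumerate}
The measure $\pi_*\mu$ has $L^p$ density on a resolution of $Y$ for some $p>1$. For a smooth volume form this is in \cite{ST1,EGZ2}, and the general case follows by H\"older's inequality on the fibres. Thus (P2) applies to \eqref{eqn:tKE}.

\subsection{The maximum principle}
Let $dV_t$ be a fixed constant multiple of $\omega_t^n$. For $s<t$, let $K(x,t;y,s)$ be the limit of the Dirichlet heat kernels of an exhaustion of $U$, and put
$$\nu_{x,t;s}=K(x,t;\cdot,s)\,dV_s,\qquad P_{s,t}f(x)=\nu_{x,t;s}(f)=\int_Uf\,d\nu_{x,t;s}.$$
As a function of $(y,s)$, $K$ solves $(-\partial_s-\Delta+R)K=0$.

\begin{lemma}\label{lem:MP}
Let $[s,t]\subset(0,T)$.
\begin{enumerate}
\item The $\nu_{x,t;s}$ are probability measures. If $v$ is bounded and continuous on $U\times[s,t]$ and $\Box v\le-F$ with $F$ bounded below, then
$$v(x,t)+\int_s^t\nu_{x,t;\sigma}(F)\,d\sigma\le\nu_{x,t;s}(v).$$
\item Let $\omega=\theta+\ddb\psi$ be a K\"ahler metric on $U$, with $\psi$ bounded and $\theta\ge c\theta_0$. If $v\in C^2(U)$ is bounded above, there are points along which $v\to\sup v$ and $\limsup\Delta_\omega v\le0$.
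\item There are $\eta_j\in C_c^\infty(U)$, increasing to $1$ and eventually equal to $1$ on each compact set, such that $\int|\na\eta_j|^2dV\to0$ uniformly on $[s,t]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\psi_1$ solve $(\theta_0+\ddb\psi_1)^n=c\mu$. Let $\psi_2\le0$ be $\theta_0$-psh and smooth on $U$, with $\psi_2\to-\infty$ along $X\backslash U$. For small $\ep$, the function $\Psi=\varphi-\ep(\psi_1+\psi_2)$ is proper and bounded below, and
$$\Box\Psi\ge\dot\varphi-n+c'e^{-\dot\varphi/n}\ge-C.$$
With this barrier the boundary terms of the exhaustion tend to zero, which gives (1). For (2), use the barrier $\psi-c\psi_2$, whose Laplacian is at most $n$.

Let $\Phi$ be constant on $(-\infty,-2j]$, with $\Phi''=1/j$ on $(-2j,-j)$ and $\Phi'=1$ afterwards. From $\int\Delta\Phi(\psi_2)\,\omega^n=0$ we get
$$\int_{\{-2j<\psi_2<-j\}}|\na\psi_2|^2\omega^n\le nj\int\theta_0\wedge\omega^{n-1}\le Cj.$$
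So (3) holds with $\eta_j=\eta(\psi_2/j)$, where $\eta$ increases from $0$ to $1$ on $[-2,-1]$.
\end{proof}

In each integration by parts on $U$ below, the flux is square integrable against the relevant measure, and that measure is bounded by a multiple of $dV$. It is therefore justified by inserting $\eta_j^2$, and we will not repeat this. By (P3), a bounded continuous subsolution $\psi$ of \eqref{eqn:MA} satisfies $\Box(\psi-\varphi)\le0$, so it stays below $\varphi$ if it starts below $\varphi$.

\subsection{Estimates for the potentials}

\begin{lemma}\label{lem:concave}
We have $\ddot\varphi\le n/t$, and $\dot\varphi$ is bounded on compact time intervals. If $T<\infty$, then $|\varphi|\le C$ and $\dot\varphi\le C$ on $[T/2,T)$, and $\varphi_t+C(T-t)$ decreases to the pull-back of a bounded $\theta_Y$-psh function $\varphi_Y$.
\end{lemma}
\begin{proof}
Fix $a>0$ and let $c_\ep=\frac n2\big((1+\ep)\log(1+\ep)+(1-\ep)\log(1-\ep)\big)$. By the concavity of $\log\det$, the function $\frac12(\varphi_{a+(1+\ep)s}+\varphi_{a+(1-\ep)s})-c_\ep s$ is a subsolution at time $a+s$, hence is at most $\varphi_{a+s}$. Letting $\ep\to0$ gives $\ddot\varphi_{a+s}\le n/s$, and we let $a\to0$. Now $\dot\varphi$ is controlled on both sides by difference quotients of $\varphi$. If $T<\infty$, then $(1-t/T)\psi_1+\int_0^t\big(n\log(1-s/T)-C\big)ds$ is a subsolution, which bounds $\varphi$ from below. The limit is $\pi^*\theta_Y$-psh, so it descends to $Y$.
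\end{proof}

The next lemma extends the convergence of potentials in \cite{ST1,EGZ2} to pairs.

\begin{lemma}\label{lem:infinite}
Suppose $T=\infty$, and let $\hat\varphi_t=t^{-1}\varphi_t-m\log t+m$. Then $\hat\varphi_t\to\varphi_Y$ uniformly as $t\to\infty$, and $|\dot\varphi_t-m\log t|+|t\partial_t\hat\varphi_t|\le C$ for $t\ge1$.
\end{lemma}
\begin{proof}
Write $\mathrm{MA}_t(\psi)=t^{n-m}(t^{-1}\theta_t+\ddb\psi)^n$ and $\mu'=e^{\varphi_Y}\mu$. Let $\psi_t$ solve $\mathrm{MA}_t(\psi_t)=c_t\mu'$ with $\int(\psi_t-\varphi_Y)\mu'=0$. Then $c_t\to1$, and the $\psi_t$ are uniformly bounded by (P1). We first show that $\psi_t\to\varphi_Y$ uniformly.

The energy $E_t(\psi)=\int_0^1\int\psi\,\mathrm{MA}_t(s\psi)\,ds$ is increasing and concave, so $E_t(\psi_t)\ge E_t(\varphi_Y)$. On bounded $\theta_Y$-psh functions, $E_t$ converges to the energy $E_Y$ of the operator $c_0(\theta_Y+\ddb\,\cdot)^m$. An $L^1$ limit $\psi$ of the $\psi_t$ is $\theta_Y$-psh. By Hartogs' lemma, $\psi_t\le\psi'+o(1)$ for every continuous $\theta_Y$-psh function $\psi'\ge\psi$. With (P2) this gives $E_Y(\psi)\ge E_Y(\varphi_Y)$. The maximizer of $E_Y(\cdot)-\int(\cdot)\mu'$ is unique up to a constant \cite{BBGZ}, so $\psi=\varphi_Y$. In particular $\psi_t\le\varphi_Y+o(1)$.

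For the lower bound, the set $E=\{\psi_t<\varphi_Y-\ep\}$ has $\mu(E)\to0$. If it is not empty, (P1) gives $\psi'$ with $\varphi_Y-C\le\psi'\le\varphi_Y$ and $\mathrm{MA}_t(\psi')\ge c\mu(E)^{-1/2}\mu$ on $E$. Let $w=(1-\ep)\varphi_Y+\ep\psi'-\ep$. Then $\{\psi_t<w\}\subset E$, and $\mathrm{MA}_t(w)\ge2\mathrm{MA}_t(\psi_t)$ on $E$ for large $t$. The comparison principle gives $\psi_t\ge w\ge\varphi_Y-C\ep$.

Now fix $\ep>0$, take $s$ large, and let $\Psi_t$ be piecewise affine in $t$ with $\Psi_t=t\psi_t$ at the times $t=s(1+\ep)^j$. Then $|\dot\Psi-\varphi_Y|\le\ep$, and $(\theta_t+\ddb\Psi_t)^n\ge t^me^{-(m+1)\ep}\mu'$ by concavity. So $\Psi_t+m(t\log t-t)-(m+2)\ep t$ is a subsolution, and $\hat\varphi_t\ge\varphi_Y-o(1)$ since $\ep$ is arbitrary. Jensen's inequality gives $\int(\dot\varphi_t-m\log t-\varphi_Y)\mu'\le o(1)$, hence $\int(\hat\varphi_t-\varphi_Y)\mu'\le o(1)$. Therefore $\hat\varphi_t\to\varphi_Y$ in $L^1$, and uniformly by Hartogs' lemma. The remaining bounds follow from $\ddot\varphi\le n/t$, by comparing the times $t/2$, $t$ and $2t$.
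\end{proof}

\subsection{The heat kernel}\label{sec:cases}
We treat both theorems at once by considering sequences of flows $\omega^i_s$, $s\in[-s_0,0]$, where $s_0\le1/2$ is small and fixed.

\smallskip
\noindent{\bf Case F.} Either $T_0=T<\infty$ and $t_i\nearrow T$, or $t_i=T_0<T$ for all $i$. In the latter situation we reset $Y=X$, $\pi=\mathrm{id}$, $\theta_Y=\theta_{T_0}$ and $\varphi_Y=\varphi_{T_0}$. We put $\omega^i_s=\omega_{t_i+s}$ and $dV_s=(\omega^i_s)^n$.

\smallskip
\noindent{\bf Case I.} $T=\infty$ and $t_i\to\infty$. We put $\omega^i_s=t_i^{-1}\omega_{t_i(1+s)}$ and $dV_s=t_i^{n-m}(\omega^i_s)^n$.

\smallskip
In both cases $R\ge-C$ and $dV_s\le C\mu$. Moreover $\omega^i_s=\theta+\ddb\phi$ with $0<\theta\le C\theta_0$ and $|\phi|\le C$, and $\omega^i_0\to\omega_Y$ as currents. Constants are independent of $i$, and we often drop this index.

\begin{lemma}\label{lem:kernel}
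There is $N$ such that $K(x,s';y,s)\le C(s'-s)^{-N}$. For $\nu_s=\nu_{x,0;s}=K\,dV_s$ and $s<s'<0$, we have
\begin{equation}\label{eqn:entropy}
\nu_{s'}(\log K)-\nu_s(\log K)=\int_s^{s'}\nu_\sigma(|\na\log K|^2+R)\,d\sigma,
\end{equation}
\begin{equation}\label{eqn:fisher}
\int_{-s_0}^{s}\nu_\sigma(|\na\log K|^2+|R|)\,d\sigma\le C\log\frac1{|s|}.
\end{equation}
\end{lemma}
\begin{proof}
Let $E\Subset U$ be open, with volume $|E|$ for $dV_s$. Apply (P1) to $\theta$, with $F\mu$ proportional to $|E|^{-1/2}1_E\,dV_s+\mu$. We have $V\ge c|s|^n$ in Case F, and $V\ge ct_i^{m-n}$ in Case I. By (P3) the solution $\psi$ satisfies $\Delta(\psi-\phi)\ge c|s||E|^{-1/2n}-n$ on $E$. Normalize $\psi$ so that $w=\phi-\psi$ lies in $[1,C]$. For $f\in C_c^\infty(E)$, the inequality $\int|\na f|^2\ge-\int f^2w^{-1}\Delta w$ yields
$$\int(|\na f|^2+nf^2)\,dV_s\ge c|s||E|^{-1/2n}\int f^2dV_s.$$
Applied to level sets, this gives the Nash inequality
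$$c|s|\,\|f\|_2^{2+1/n}\le\big(\|\na f\|_2^2+n\|f\|_2^2\big)\|f\|_1^{1/n}.$$
Since $R\ge-C$, positive Dirichlet solutions of the heat equation and of its conjugate have controlled $L^1$ norms, and the derivative of $\|f\|_2^2$ in their own time direction is at most $-2\|\na f\|_2^2+C\|f\|_2^2$. Nash's argument on $[s,(s+s')/2]$ and the semigroup property now give the bound for $K$.

To get \eqref{eqn:entropy}, integrate $(\partial_s+\Delta-R)(K\log K)=K(|\na\log K|^2+R)$ against $\eta_j^2$. The error is absorbed by the Cauchy-Schwarz inequality, because $K(1+\log K)^2$ is bounded. Finally $\nu_s(\log K)\ge-\log\int dV_s\ge-C$, and \eqref{eqn:fisher} follows.
\end{proof}

\section{Gradient estimates}\label{sec:grad}

In this section we prove that the gradient estimates for the heat equation along a smooth Ricci flow remain valid on $(X,B)$. By Lemma \ref{lem:MP}, the main point is to show that the relevant quantities are bounded near $X\backslash U$. We will use the following result.

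\begin{theorem}[{\cite[Theorem 1.1]{GSS}, \cite[Theorem 1.2]{CCHSTT}}]\label{thm:RCD}
Let $Z$ be a compact normal K\"ahler space of dimension $n\ge2$ with klt singularities. Let $\omega$ be a positive current with bounded potentials in a K\"ahler class, such that $\omega^n$ has $L^p$ density, $p>1$, with respect to an adapted measure. If $\omega$ is a smooth K\"ahler metric on $Z_{\rm reg}$ with $\ric(\omega)\ge-\omega$, then the completion of $(Z_{\rm reg},\omega,\omega^n)$ is an $\mathrm{RCD}(-1,2n)$ space, and $\omega$ dominates a K\"ahler form on $Z$.
\end{theorem}

We also need an elementary observation about K\"ahler metrics $\omega_j$ and $\omega$, which may depend on time:
\begin{equation}\label{eqn:strong}
\text{if }\omega_j\to\omega\text{ and }\log(\omega_j^n/\omega^n)\to0\text{ weakly, then }\omega_j\to\omega\text{ in }L^1_{loc}.
\end{equation}
Indeed, the nonnegative functions $\tr_\omega\omega_j-n-\log(\omega_j^n/\omega^n)$ tend to zero weakly, hence in $L^1_{loc}$.

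\subsection{The elliptic case}
Fix $[a,b]\subset(0,T)$.

\begin{lemma}\label{lem:elliptic}
Let $h>0$ be small, let $t-h,t\in[a,b]$, and let $\psi$ be bounded, $\theta_{t-h}$-psh and smooth on $U$. Let $\omega=\theta_t+\ddb\phi$ solve $\omega^n=e^{(\phi-\psi)/h}\mu$. Then $\omega\ge c\theta_0$ for some $c>0$. Moreover, for every bounded $f\in C^\infty(U)$, the equation $u-h\Delta_\omega u=f$ has a solution with $|u|\le\sup|f|$ and with $|\na u|_\omega$ bounded.
\end{lemma}
\begin{proof}
By \cite{BCHM} there is a small projective modification $Z\to X$, isomorphic over $U$, on which the strict transform of $B$ is $\mathbb R$-Cartier and relatively ample. Then $Z$ is klt. We can write $\mu=|s_B|^{-2}\Omega$, where $\Omega$ is an adapted measure of $Z$, $\log|s_B|^2$ is $\Theta$-psh, $\ric(\Omega)=\Theta-\chi$, and $\Theta+C\theta_0$ is K\"ahler on $Z$. For small $h$ the form $\beta=h^{-1}\theta_{t-h}+\Theta$ is K\"ahler. By (P2) there are smooth $\beta$-psh functions $F_j$ decreasing to $h^{-1}\psi+\log|s_B|^2$. We solve
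$$\omega_j^n=e^{\phi_j/h-F_j}\Omega,\qquad\omega_j=\theta_t+j^{-1}\beta+\ddb\phi_j.$$
Since $e^{-F_1}\Omega\le e^{-F_j}\Omega\le C\mu$, the numbers $\sup\phi_j$ are bounded, and the $\phi_j$ are uniformly bounded by (P1) on $Z$. The metric $\omega_j$ is smooth on $Z_{\rm reg}$, and
$$\ric(\omega_j)\ge\Theta-\chi+h^{-1}(\theta_t-\omega_j)-\beta=-h^{-1}\omega_j.$$
By Theorem \ref{thm:RCD}, $\tr_{\omega_j}\theta_0$ is bounded. The Chern-Lu inequality and Lemma \ref{lem:MP}(2), applied to $\log\tr_{\omega_j}\theta_0-C\phi_j$, make the bound independent of $j$. Hence the $\omega_j$ are uniformly equivalent to $\theta_0$ on compact subsets of $U$. Every limit of the $\phi_j$ solves the equation for $\phi$, so $\phi_j\to\phi$ locally uniformly. By \eqref{eqn:strong}, $\omega_j\to\omega$ in $L^1_{loc}(U)$, and $\omega\ge c\theta_0$.

On an RCD space the heat semigroup satisfies $\mathrm{Lip}(e^{s\Delta}f)\le C(1+s^{-1/2})\|f\|_\infty$, where $C$ depends only on the lower Ricci bound \cite{AGS}. So the functions $u_j=\int_0^\infty e^{-s}e^{hs\Delta_{\omega_j}}f\,ds$ solve $u_j-h\Delta_{\omega_j}u_j=f$, with $|u_j|\le\sup|f|$ and $|\na u_j|_{\omega_j}\le C$. We pass to the limit in the weak form of this equation.
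\end{proof}

\subsection{The parabolic case}

\begin{prop}\label{prop:bounded}
Let $[s,t]\subset(a,b)$. Then $\omega_\sigma\ge c\theta_0$ for $\sigma\in[s,t]$. For every $f\in C_c^\infty(U)$, the function $|\na P_{s,\sigma}f|$ is bounded on $U\times[s,t]$.
\end{prop}
\begin{proof}
Put $\sigma_k=a+kh\le b$, $\varphi^0=\varphi_a$ and $F^0=\dot\varphi_a$. Define $\omega^k=\theta_{\sigma_k}+\ddb\varphi^k$ inductively by
$$(\omega^k)^n=e^{F^k}\mu,\qquad F^k=h^{-1}(\varphi^k-\varphi^{k-1}).$$
On $U$ we have $\omega^k-\omega^{k-1}=h(\chi+\ddb F^k)=-h\ric(\omega^k)$. We write $\Delta_k$, $\tr_k$ for the operators of $\omega^k$. Constants are independent of $h$, and Lemma \ref{lem:MP}(2) is used throughout.

\smallskip
\noindent{\bf Step 1.} We claim that $\sup_k\|\varphi^k-\varphi_{\sigma_k}\|_\infty\to0$ as $h\to0$. By Lemma \ref{lem:concave}, $h\dot\varphi_{\sigma_k}\le\varphi_{\sigma_k}-\varphi_{\sigma_{k-1}}+Ch^2$. So $\varphi_{\sigma_k}$ is a supersolution of the scheme up to an error $Ch^2$ at each step, and $\varphi^k\le\varphi_{\sigma_k}+Ch$. The average of $\varphi$ over $[\sigma-\ep,\sigma+\ep]$ is a subsolution of \eqref{eqn:MA}. It is $C\ep$-close to $\varphi_\sigma$, and its second time derivative is bounded by $C/\ep$. In the same way we get $\varphi^k\ge\varphi_{\sigma_k}-C\ep-Ch/\ep$, which proves the claim.

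\smallskip
\noindent{\bf Step 2.} We claim that $|F^k|\le C$ and $F^k-F^{k-1}\le C/k$. The concavity of $\log\det$ gives
$$h(\Delta_kF^k+\tr_k\chi)\le F^k-F^{k-1}\le h(\Delta_{k-1}F^k+\tr_{k-1}\chi).$$
Choose $C_0$ with $C_0\theta_\sigma\pm\chi\ge\theta_0$ on $[a,b]$, and put $E^k=F^k+C_0\varphi^k$. Then
\begin{equation}\label{eqn:Ek}
(1-h\Delta_k)E^k\ge E^{k-1}+C_0h(F^k-n)+h\,\tr_k\theta_0,
\end{equation}
$$(1-h\Delta_{k-1})(F^k-C_0\varphi^{k-1})\le F^{k-1}-C_0\varphi^{k-1}+C_0nh.$$
The first inequality and Gronwall's lemma bound $F^k$ from below, and the second one then bounds it from above. Next, for $G^k=F^k-F^{k-1}$ we have
$$h\Delta_kG^{k+1}=\tr_k(\omega^{k+1}+\omega^{k-1})-2n\ge n(e^{G^{k+1}/n}-1)-G^k.$$
So $S_k=\sup\max(G^k,0)$ satisfies $S_{k+1}+S_{k+1}^2/2n\le S_k$, and $S_k\le C/k$.

\smallskip
\noindent{\bf Step 3.} Let $l_k=\log\tr_k\theta_0$. It is bounded above for $k\ge1$ by Lemma \ref{lem:elliptic}. The Cauchy-Schwarz inequality gives $\langle\omega^{k-1},\theta_0\rangle_{\omega^k}\ge(\tr_k\theta_0)^2/\tr_{k-1}\theta_0$. So the Chern-Lu inequality implies
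$$h\Delta_kl_k\ge e^{l_k-l_{k-1}}-1-Che^{l_k}.$$
Put $Q_k=khl_k-C_1E^k$ with $C_1$ large. Using \eqref{eqn:Ek} and the inequality $k(x-1)\ge(k-1)\log x-1$, we get $(1-h\Delta_k)Q_k\le Q_{k-1}+Ch$. Hence $khl_k\le C$.

We regard the $\omega^k$ as a step function of time. Away from the time $a$, they dominate $c\theta_0$ and are uniformly equivalent to $\theta_0$ on compact subsets of $U$. By Step 1, $\omega^k\to\omega$ and $F^k\to\dot\varphi$ weakly in space-time. By \eqref{eqn:strong}, $\omega^k\to\omega$ in $L^1_{loc}(U\times(a,b))$. This proves the first assertion.

\smallskip
\noindent{\bf Step 4.} Choose $k_0$ with $\sigma_{k_0}\to s$. Let $u^{k_0}=f$, and solve $u^k-h\Delta_ku^k=u^{k-1}$ by Lemma \ref{lem:elliptic}. Each function $e_k=|\na u^k|^2_{g^k}$ is bounded. With $\xi=\na_{g^k}u^k$, Bochner's formula gives
$$h\Delta_ke_k=2h|\na^2u^k|^2+e_k-2\,du^{k-1}(\xi)+|\xi|^2_{g^{k-1}}\ge2h|\na^2u^k|^2+e_k-e_{k-1}.$$
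Therefore $e_k\le\sup e_{k_0}\le C$. Multiply by $\eta e^{F^k}\mu$ with $0\le\eta\in C_c^\infty(U)$, integrate, and sum by parts in $k$. Since $F^{k+1}-F^k\le Ch$ for $k\ge k_0$, we get $\sum_kh\int\eta|\na^2u^k|^2\mu\le C$. So $\ddb u^k$ and $h^{-1}(u^k-u^{k-1})$ are locally bounded in $L^2$. A subsequence converges to a bounded solution of $\Box u=0$ with initial value $f$ and $|\na u|\le C$. By Lemma \ref{lem:MP}(1), this solution is $P_{s,\sigma}f$.
\end{proof}

For compact smooth flows the following estimates are standard; see \cite{HN,Zh,Ba}.

\begin{corr}\label{cor:grad}
Let $0<s<t<T$ and $P=P_{s,t}$. Let $f$ be bounded, and in $W^{1,2}_{loc}(U)$ wherever $\na f$ appears. Then
\begin{gather}
|\na Pf|^2+2\int_s^tP_{\sigma,t}|\na^2P_{s,\sigma}f|^2d\sigma\le P|\na f|^2,\label{eqn:G1}\\
2(t-s)|\na Pf|^2\le P(f^2)-(Pf)^2\le2(t-s)P|\na f|^2,\label{eqn:G2}\\
(t-s)|\na\log Pf|^2\le-\log Pf\qquad\text{if }0<f\le1.\label{eqn:G3}
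\end{gather}
If $\Box u=0$, $q=1-|\na u|^2\ge0$, and $V$ is $\na u$ or $J\na u$, then
\begin{equation}\label{eqn:G4}
|V(Pf)-P(Vf)|^2\le q\,P|\na f|^2.
\end{equation}
\end{corr}
\begin{proof}
Suppose first that $f$ is smooth and constant outside a compact set, and put $v=P_{s,\sigma}f$. We have $\Box|\na v|^2=-2|\na^2v|^2$, and $\Box(Vv)=-2\langle\na V,\na^2v\rangle$ because $J$ is parallel. The functions
$$|\na v|^2,\qquad(\sigma-s)\frac{|\na v|^2}v+v\log v,\qquad\pm2Vv+\alpha|\na v|^2+\alpha^{-1}|\na u|^2\quad(\alpha>0)$$
are subsolutions, and they are bounded by Proposition \ref{prop:bounded}. Lemma \ref{lem:MP} gives \eqref{eqn:G1}, \eqref{eqn:G3} and, after optimizing in $\alpha$, \eqref{eqn:G4}. The identity $P(f^2)-(Pf)^2=2\int_s^tP_{\sigma,t}|\na v|^2d\sigma$ and the subsolution property of $|\na v|^2$ give \eqref{eqn:G2}. The general case follows by cutting off with $\eta_j$ and smoothing, since $K$ is bounded.
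\end{proof}

\begin{corr}\label{cor:schwarz}
In Cases F and I we have $\omega^i_s\ge c\,\pi^*\theta_Y$. Consequently $\omega_Y\ge c\theta_Y$, and for a fixed Fubini-Study distance on $Y$,
\begin{equation}\label{eqn:conc}
\nu_{x,0;s}\big(\mathrm{dist}(\pi(x),\pi(\cdot))^2\big)\le C|s|.
\end{equation}
\end{corr}
\begin{proof}
The function $S=\tr_{\omega_t}\theta_Y$ is bounded on compact time intervals, and $\Box\log S\le CS$. In Case F put
\begin{equation}\label{eqn:v}
v=\varphi+(T_0-t)\dot\varphi,\qquad\text{so that }\Box v=S-n.
\end{equation}
Near $T_0$, Lemma \ref{lem:concave} gives $\varphi_Y-C\le v\le C$, and we apply the maximum principle to $\log S-C'v$. In Case I we apply it to $Q=\log(tS)-C'(\dot\varphi-m\log t)$. Indeed $\Box Q\le C/t-S$, which is negative where $Q$ is large. Finally, the squared chordal distance from $\pi(x)$ now has bounded Laplacian, which gives \eqref{eqn:conc}.
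\end{proof}

\section{Continuity estimates}\label{sec:cont}

In this section we prove the following equicontinuity of the distances $d^i_0$ of $\omega^i_0$.

\begin{prop}\label{prop:equi}
In Cases F and I, suppose $x_i,x_i'\in U$, and that $\pi(x_i)$ and $\pi(x_i')$ converge to the same point $y_0\in Y$. Then $d^i_0(x_i,x_i')\to0$. In Case F we also have $\varphi_{t_i}(x_i)\to\varphi_Y(y_0)$.
\end{prop}

\subsection{A Morrey type estimate}

\begin{lemma}\label{lem:morrey}
Let $\nu_s=\nu_{x,0;s}$ and $-s_0\le s<s'<0$. Suppose $\rho\in W^{1,2}_{loc}(U)$ is bounded and $\int_\sigma^0\nu_{\sigma'}(|\na\rho|^2)\,d\sigma'\le A|\sigma|$ for all $\sigma\in[s,s']$. Then
$$|\nu_s(\rho)-\nu_{s'}(\rho)|^2\le CA|s|\log(1/|s|).$$
In particular, if $\rho$ is bounded and $1$-Lipschitz for $d^i_0$, then
\begin{equation}\label{eqn:morrey}
|\nu_s(\rho)-\rho(x)|^2\le C|s|\log(1/|s|).
\end{equation}
\end{lemma}
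\begin{proof}
We have
\begin{equation}\label{eqn:drift}
\frac d{d\sigma}\nu_\sigma(\rho)=\nu_\sigma\big(\langle\na\rho,\na\log K\rangle\big).
\end{equation}
By \eqref{eqn:fisher}, the variation of $\nu(\rho)$ on $[\sigma,\sigma/2]$ is at most $C(A|\sigma|\log(1/|\sigma|))^{1/2}$. The first claim follows by summing over dyadic intervals.

For the second one, let $w_\sigma=\int_\sigma^0|\sigma'|R\,d\sigma'$. This function is bounded by Lemma \ref{lem:concave}, and $w_\sigma\ge-C\sigma^2$. Since $\ddb R=-\partial_\sigma^2\omega$, we have $\ddb w_\sigma=\omega^i_\sigma-|\sigma|\ric(\omega^i_\sigma)-\omega^i_0$. Hence $\Box w=\tr_{\omega^i_\sigma}\omega^i_0-n\ge|\na\rho|^2-n$. By Lemma \ref{lem:MP} the hypothesis holds with a uniform $A$, and we let $s'\to0$.
\end{proof}

\subsection{Bergman kernels}

\begin{lemma}\label{lem:agmon}
Let $(M,\omega)$ be a quasi-projective manifold with a K\"ahler metric and a smooth volume form $\mu'$. Let $L$ be a hermitian line bundle whose curvature satisfies $\Theta(L)+\ric(\mu')\ge k\omega$. Let $\rho$ be bounded with $|\na\rho|\le1$, and let $\lambda=\sqrt k/4$. Suppose two linear functionals on the space of holomorphic sections in $L^2(\mu')$ satisfy
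$$|\ell_1(S)|\le C_1\|e^{\lambda\rho}S\|,\qquad|\ell_2(S)|\le C_2\|e^{-\lambda\rho}S\|.$$
Then $|\langle\ell_1,\ell_2\rangle|\le2C_1C_2$.
\end{lemma}
\begin{proof}
$M$ carries a complete K\"ahler metric. So by \cite{De1}, every $\bar\partial$-closed $L^2$ form $\alpha$ of type $(0,q)$, $q\ge1$, with values in $L$ equals $\bar\partial\alpha'$ with $k\|\alpha'\|^2\le\|\alpha\|^2$. Let $\mathcal D=\bar\partial+\bar\partial^*$, where $\bar\partial$ has its maximal domain. This operator is self-adjoint, its kernel consists of the holomorphic sections, and its nonzero spectrum lies in $\{|z|\ge\sqrt k\}$. Multiplication by $e^{\pm\lambda\rho}$ preserves its domain, and $e^{-\lambda\rho}\mathcal De^{\lambda\rho}-\mathcal D$ has norm at most $\lambda$. Integrating the resolvent over $|z|=\sqrt k/2$, we find $\|e^{-\lambda\rho}\Pi e^{\lambda\rho}\|\le2$ for the Bergman projection $\Pi$. If $S_2$ represents $\ell_2$, then
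$$\|e^{\lambda\rho}S_2\|=\sup\{|\ell_2(\Pi F)|:\|e^{-\lambda\rho}F\|\le1\}\le2C_2.$$
Now apply $\ell_1$ to $S_2$.
\end{proof}

Approximating $k[\theta_Y]$ by integral classes, we choose for every real $k\ge2$ a hermitian line bundle $L_k$ on $Y$ with curvature $k\theta_Y+\beta_k$, where $C_*\theta_Y\le\beta_k\le C\theta_Y$. The constant $C_*$ is large and fixed. In the rest of this section, constants may depend on $y_0$ but not on $k$.

\begin{lemma}\label{lem:OT}
Let $(X,B)$ be a projective klt pair, and let $\pi:X\to Y$ be a morphism with $\pi_*\mathcal O_X=\mathcal O_Y$ such that $-(K_X+B)$ is $\pi$-ample. If $C_*$ is large, then for every $k$ and every bounded $\theta_Y$-psh function $\psi$ there is $S\in H^0(Y,L_k)$ with
$$|S(y_0)|=1,\qquad\int_X|S|^2e^{-k\psi}\mu\le Ce^{-k\psi(y_0)}.$$
\end{lemma}
\begin{proof}
We use the tie-breaking method of Kawamata and Shokurov. Let $A$ be very ample on $Y$, with $\pi^*A-(K_X+B)$ ample. Take a log resolution $p:X'\to X$ on which the ideal of $y_0$ becomes $\mathcal O(-F)$, and write $K_{X'}+B'=p^*(K_X+B)$. We may assume that there is an effective divisor $E_0$ with small coefficients such that $H=A-K_{X'}-B'-E_0$ is ample, and that all these divisors together have simple normal crossings. After perturbing $E_0$, there is $c>0$ such that
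$$B'+E_0+cF=E+G-E_1.$$
Here $E$ is a single component of $F$, $G$ has coefficients in $[0,1)$, $E_1$ is effective, integral and $p$-exceptional, and neither $G$ nor $E_1$ contains $E$. Then
$$L_k+E_1-K_{X'}-E=G+H+c(A-F)+\big(L_k-(1+c)A\big).$$
We give $G$ its canonical singular metric, $H$ a positive metric, and the free divisor $A-F$ a semi-positive metric. We multiply the metric of the last term by $e^{-k\psi}$. The total curvature dominates a fixed K\"ahler form on $X'$.

On $E$, the bundle $L_k$ is trivial and $\psi=\psi(y_0)$. So the product of $s_{E_1}|_E$ and a unit vector of $L_k$ at $y_0$ has squared $L^2$ norm $Ce^{-k\psi(y_0)}$. By the Ohsawa-Takegoshi-Manivel theorem \cite{De2}, it extends to a section $S'$ of $L_k+E_1$ with
$$\int_{X'}\frac{|S'|^2e^{-k\psi}}{|s_G|^2|s_E|^2\log^2|s_E|^2}\,dV_{X'}\le Ce^{-k\psi(y_0)}.$$
Since $E_1$ is exceptional, $S'=s_{E_1}S$ with $S\in H^0(Y,L_k)$. The poles of $\mu$ are given by $B'\le E+G-E_1$, and the coefficient of $E$ in $B'$ is less than $1$. The estimate follows.
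\end{proof}

Given an $L^2$ norm on $H^0(Y,L_k)$, we denote by $\cB_k(y,y')$ the absolute value of the inner product of the evaluations at $y$ and $y'$ in unit frames of $L_k$. It is continuous on $Y\times Y$.

\subsection{Proof of Proposition \ref{prop:equi}}
Let $\rho_i=\min(d^i_0(x_i,\cdot),1)$. We must show that $\rho_i(x_i')-\rho_i(x_i)\to0$.

\smallskip
\noindent{\bf Case F.} We use the original time variable. Let $k$ be large and $t=T_0-1/k$, and use the norm $\|S\|^2=\int|S|^2e^{-k\varphi_t}\mu$. We have
$$k\theta_Y+\beta_k+k\ddb\varphi_t+\ric(\mu)=k\omega_t+\beta_k,$$
so Lemma \ref{lem:agmon} applies on $(U,\omega_t)$. The $L^2$ holomorphic sections on $U$ extend to $X$, so they come from $Y$. Since $k\varphi_Y\le k\varphi_t+C$, Lemma \ref{lem:OT} gives
\begin{equation}\label{eqn:diag}
\cB_k(y_0,y_0)\ge c\,e^{k\varphi_Y(y_0)}.
\end{equation}

With $v$ as in \eqref{eqn:v}, the function $Q=\log|S|^2-kv$ satisfies $\Box Q\le kn+\tr_\omega\beta_k\le Ck$. At time $t$ it equals $\log(|S|^2e^{-k\varphi_t}\mu/\omega_t^n)$. Write $\nu=\nu_{x_i,t_i;t}$ and $v_i=v(x_i,t_i)$, and define $\nu'$, $v_i'$ from $x_i'$. For large $i$ and any bounded $\rho$, Lemma \ref{lem:MP}, Jensen's inequality and Lemma \ref{lem:kernel} give
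\begin{equation}\label{eqn:MV}
\log|S(\pi(x_i))|^2-kv_i+2\lambda\nu(\rho)\le C+\nu(Q+2\lambda\rho)\le C\log k+\log\|e^{\lambda\rho}S\|^2.
\end{equation}
We use this at $x_i$ with $\rho$, and at $x_i'$ with $-\rho$. If $|\na\rho|_{g_t}\le1$, Lemma \ref{lem:agmon} yields
\begin{equation}\label{eqn:two}
\log\cB_k(\pi(x_i),\pi(x_i'))-\frac k2(v_i+v_i')+\frac{\sqrt k}4\,|\nu(\rho)-\nu'(\rho)|\le C\log k.
\end{equation}
By Lemma \ref{lem:concave} and upper semicontinuity, $\limsup v_i\le\limsup\varphi_{t_i}(x_i)\le\varphi_Y(y_0)$, and likewise for $x_i'$. Taking $x_i'=x_i$ and using \eqref{eqn:diag}, we get $\liminf v_i\ge\varphi_Y(y_0)-Ck^{-1}\log k$. Hence $\varphi_{t_i}(x_i)\to\varphi_Y(y_0)$. For general $x_i'$ we get
\begin{equation}\label{eqn:W1}
\limsup_{i\to\infty}\ \sup_{|\na\rho|\le1}|\nu(\rho)-\nu'(\rho)|\le Ck^{-1/2}\log k.
\end{equation}

Fix $t_*<T_0$. For large $k$, \eqref{eqn:G2} bounds the gradient of $P_{t_*,t}\rho_i$ by $(T_0-t_*)^{-1/2}$. Apply \eqref{eqn:W1} to this function and let $k\to\infty$. This shows that $\nu_{x_i,t_i;t_*}(\rho_i)-\nu_{x_i',t_i;t_*}(\rho_i)\to0$. We conclude by \eqref{eqn:morrey}, letting $t_*\to T_0$.

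\smallskip
\noindent{\bf Case I.} By the canonical bundle formula \cite{Am,FG}, there is a klt pair $(Y,B_Y)$. Let $\mu_Y$ be an adapted measure for it. By H\"older's inequality on a resolution, $\pi_*\mu$ has $L^p$ density with respect to $\mu_Y$ for some $p>1$. Choose a Zariski open set $Y^\circ\subset\pi(U)\cap Y_{\rm reg}$, disjoint from $B_Y$, over which a log resolution of $(X,B)$ is log smooth. Then $\pi_*\mu$ is smooth and positive on $Y^\circ$. Since $\omega_Y\ge c\theta_Y$, the function $\varphi_Y$ has locally bounded Laplacian there, and so it is smooth \cite{Wa}.

The $\rho_i$ are bounded in $W^{1,2}_{loc}(U)$, because $\dd{\rho_i}\le\omega^i_0$. Along a subsequence they converge in $L^1(\mu)$ to a function $\rho_\infty$ with $\dd{\rho_\infty}\le\pi^*\omega_Y$. The general fibre of $\pi|_U$ is connected, so $\rho_\infty$ is the pull-back of a bounded function on $Y^\circ$ with $|\na\rho_\infty|_{\omega_Y}\le1$. Put $\nu=\nu_{x_i,0;-1/k}$ and $\nu'=\nu_{x_i',0;-1/k}$. These measures are at most $Ck^N\mu$, so $(\nu+\nu')(|\rho_i-\rho_\infty|)\to0$. By \eqref{eqn:morrey}, it now suffices to prove \eqref{eqn:W1} with the supremum taken over bounded functions on $(Y^\circ,\omega_Y)$. We may assume $m>0$.

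We use the norm $\|S\|^2=\int_Y|S|^2e^{-k\varphi_Y}\mu_Y$. Lemma \ref{lem:agmon} applies on $(Y^\circ,\omega_Y)$ since $C_*$ is large. Lemma \ref{lem:OT} for the identity map of $(Y,B_Y)$ gives \eqref{eqn:diag}. On the rescaled flow, $Q=\log|S|^2-k\hat\varphi$ satisfies $\Box Q\le Ck$, and $k|\hat\varphi-\varphi_Y|\le1$ for large $i$ by Lemma \ref{lem:infinite}. The density of $\pi_*\nu$ has norm at most $Ck^N$ in $L^p(\mu_Y)$, so its relative entropy is at most $C\log k$. Jensen's inequality on $Y$ therefore gives \eqref{eqn:MV} with $v_i=\varphi_Y(\pi(x_i))$. Then \eqref{eqn:two} and \eqref{eqn:W1} follow as before.\qed

\medskip
From now on we write $\hat d_t=d_t$ if $T<\infty$, and $\hat d_t=t^{-1/2}d_t$ if $T=\infty$.

\begin{corr}\label{cor:regular}
For $0<t<T$, $d_t$ extends to a distance on $X$ inducing the analytic topology. For every $\ep>0$ there is $\delta>0$ such that, for all $t$ close enough to $T$,
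\begin{equation}\label{eqn:equi}
\mathrm{dist}(\pi(x),\pi(x'))\le\delta\quad\Longrightarrow\quad\hat d_t(x,x')\le\ep.
\end{equation}
The diameter of $\hat d_t$ stays bounded as $t\to T$. If $T<\infty$, then $\varphi_Y$ is continuous and $\varphi_t\to\varphi_Y$ uniformly.
\end{corr}
\begin{proof}
Case F with $T_0=t$ shows that $d_t$ extends continuously to $X\times X$, and the extension separates points because $\omega_t\ge c\theta_0$. The implication \eqref{eqn:equi} follows from the compactness of $Y$, and the diameter bound from its connectedness. The last claim follows because $\varphi_{t_i}(x_i)\to\varphi_Y(y_0)$ for all sequences as in Proposition \ref{prop:equi}.
\end{proof}

\section{Distance estimates}\label{sec:dist}

In this section we prove the sharp lower bound for the distances. From now on $T_0=T$ in Case F.

\subsection{An auxiliary potential}

\begin{lemma}\label{lem:D}
For $a\in(0,1)$ there are $A\ge1$ and $s_a>0$ with the following property. For large $i$ there is a bounded continuous function $D\ge0$ on $U\times[-s_a,0]$, smooth in time, such that
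$$(1-a)\omega_Y\le\omega^i_s-\ddb D,\qquad\Box D\ge(1-a)\tr_{\omega^i_s}\omega_Y-A,\qquad\partial_sD\le A,$$
and $\sup D(\cdot,0)\to0$ as $i\to\infty$.
\end{lemma}
\begin{proof}
In Case F, define $t'$ by $t=at'+(1-a)T$, and in the original time variable put
$$D=\varphi_t-a\varphi_{t'}-(1-a)\varphi_Y+C_a(T-t)^2.$$
By Lemma \ref{lem:concave}, $D\ge0$ and $\partial_tD=\dot\varphi_t-\dot\varphi_{t'}-2C_a(T-t)\le A$. By Corollary \ref{cor:regular}, $D\to0$ uniformly as $t\to T$. We have $\omega_t-\ddb D=a\omega_{t'}+(1-a)\omega_Y$. The bound for $\Box D$ follows from
$$a\,\tr_{\omega_t}\omega_{t'}-n-\log(\omega_{t'}^n/\omega_t^n)\ge n\log a.$$
In Case I, put $D=(1+s)(\hat\varphi_{t_i(1+s)}-\varphi_Y+\ep_i)$ with $\ep_i=\sup_{t\ge t_i/2}\|\hat\varphi_t-\varphi_Y\|_\infty$. Then $\omega^i_s-\ddb D=t_i^{-1}\theta_0+(1+s)\omega_Y$, and $\partial_sD$ is bounded by Lemma \ref{lem:infinite}.
\end{proof}

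\subsection{The local estimate}
We consider the following data. The flow $g_t$, $t\in[-4,0]$, is a parabolic rescaling of a compact piece of our flow, and $R\ge-1$. The function $u$ satisfies $\Box u=0$ and $|\na u|\le1$. The functions $\rho\in W^{1,2}_{loc}(U)$ and $D\ge0$ are bounded and continuous, $D$ is smooth in time, and
\begin{equation}\label{eqn:hyp}
\dd\rho\le\omega_t-\ddb D,\qquad\Box D\ge|\na\rho|^2-A,\qquad\partial_tD\le A,\qquad D(\cdot,0)\le1.
\end{equation}
Finally, $\gamma:[-\ell,\ell]\to U$ is a smooth path of unit speed for $g_0$. We write $\nu^\sigma_t=\nu_{\gamma(\sigma),0;t}=K^\sigma dV_t$ and define
$$e(\sigma)=1-\langle\na u,\gamma'(\sigma)\rangle_{g_0},\qquad r(\sigma)=\frac13\int_{-4}^{-1}\nu_t^\sigma(\rho)\,dt,$$
$$F(\sigma)=\int_{-4}^{-1}\nu_t^\sigma(|\na\log K^\sigma|^2+|R|)\,dt.$$
By Lemma \ref{lem:MP} and \eqref{eqn:G1},
\begin{equation}\label{eqn:Dbound}
\nu_t^\sigma(D)+\int_t^0\nu_s^\sigma(|\na\rho|^2)\,ds\le5A,\qquad|r'|^2\le2A.
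\end{equation}
The next proposition improves the last bound to the sharp one on average. Fix a smooth function $\zeta\ge0$ supported in $(-1,1)$ with $\int\zeta=1$, and put $\zeta_\ell(\sigma)=\ell^{-1}\zeta(\sigma/\ell)$.

\begin{prop}\label{prop:local}
Given $A,F_0\ge1$ and $\delta\in(0,1)$, there are $\ell,\ep_0>0$ such that if
$$e(0)+\frac1{2\ell}\int_{-\ell}^\ell e\le\ep_0,\qquad F(0)+\frac1{2\ell}\int_{-\ell}^\ell F\le F_0,$$
then $\int\zeta_\ell\,r'\le1+\delta$.
\end{prop}
\begin{proof}
Fix $\Lambda$ with $\delta\Lambda^2>10A$. The number $\ell$ and a number $\kappa\in(0,1)$ will be chosen in Step 5, in terms of $A,F_0,\delta$ only. Suppose there is a sequence of counterexamples with $\ep_0\to0$. We omit its index, and $\lim$ denotes the limit along a fixed nonprincipal ultrafilter. In this proof ``bounded'' means uniformly bounded along the sequence. We normalize $\rho$ by $r(0)=0$, and write
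$$\nu_t=\nu^0_t,\quad K=K^0,\quad V_1=\na u,\quad V_2=J\na u,\quad b=e^{-\kappa^2D/2},\quad W=b\,e^{\ii\kappa\rho}.$$
Since $\Box q=2|\na^2u|^2$ and $q\le2e$ along $\gamma$,
\begin{equation}\label{eqn:split}
\sup_t\nu_t(q)+\int_{-4}^0\nu_t(|\na^2u|^2)\,dt\to0.
\end{equation}
A bounded sequence $f$ of functions at times $t\in[-4,-1]$ is called {\em null} if $\lim\nu_t(|f|)=0$, and $f\approx f'$ means that $f-f'$ is null. By \eqref{eqn:G3}, if $|f|\le1$ and $\nu_t(|f|)$ is small, then $\nu^\sigma_t(|f|)$ is small uniformly in $|\sigma|\le\ell$.

\smallskip
\noindent{\bf Step 1. Translations.} Let $s<t$ lie in $[-4,-1]$ with $h=t-s$ fixed, and let $f$ be a bounded sequence at time $s$. Consider
\begin{equation}\label{eqn:word}
P_{s_j,t}V_{l_j}P_{s_{j-1},s_j}\cdots V_{l_1}P_{s,s_1}f,\qquad s<s_1<\dots<s_j\le t,
\end{equation}
where the gaps between $s,s_1,\dots,s_j$ are bounded below along the sequence. We claim that, up to a null sequence, this depends neither on the times $s_1,\dots,s_j$ nor on the order of the vector fields.

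By \eqref{eqn:G2}, the operators $V_lP$ preserve bounded sequences and null sequences. Independence of the times then follows from \eqref{eqn:G4} and \eqref{eqn:split}. To interchange two adjacent vector fields, let $f'$ be the heat solution to which the first one is applied. By \eqref{eqn:G1} and \eqref{eqn:split}, we may apply it at a time when $\nu(|\na^2f'|^2)\le C$ and $\nu(|\na^2u|^2)\to0$. Then $\nu(|\na V_lf'|^2)\le C$. By \eqref{eqn:G4}, $V_2PV_1f'-V_1PV_2f'$ differs from $P[V_2,V_1]f'$ by a term tending to zero in $L^1(\nu)$. Since $|[V_2,V_1]|\le C|\na^2u|$, the claim follows.

For $\alpha\in\mathbb N^2$, let $f_\alpha$ be the expression \eqref{eqn:word} with $\alpha_l$ factors $V_l$ in a fixed order, and with $[s,t]$ divided into $j+1=|\alpha|+1$ equal parts. By \eqref{eqn:G2},
$$|f_\alpha|^2+|\na f_\alpha|^2\le\big(C(j+1)/h\big)^{j+1}P_{s,t}|f|^2.$$
So $\cT_zf=\sum_\alpha z^\alpha f_\alpha/\alpha!$ converges for all $z=(z_1,z_2)\in\mathbb R^2$, and $\cT_0f=P_{s,t}f$. For $z$ in a bounded set,
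\begin{equation}\label{eqn:transl}
|\cT_zf|^2+|\na\cT_zf|^2\le C\,P_{s,t}|f|^2,\qquad V_l\cT_zf\approx\partial_{z_l}\cT_zf,
\end{equation}
where $C$ depends only on $h$ and the bounded set. The same holds for all $z$-derivatives of $\cT_zf$.

\smallskip
\noindent{\bf Step 2. Choice of a time slice.} Pick $t_0\in[-4,-7/2]$ with $\nu_{t_0}(|\na\log K|^2)\le2F_0$. Multiply $dV$ by a constant so that $\nu_{t_0}(\log K)=0$. By \eqref{eqn:G2} and truncation, $\nu_{t_0}(\log^2K)\le C$. Let $\Phi=P_{t_0,t}\min(K,1)$. For $t\in[t_0,-1]$, the bound $R\ge-1$, Jensen's inequality and \eqref{eqn:entropy} give
$$0<\Phi\le1,\qquad\int\Phi\,dV_t\le C,\qquad\nu_t(|\log\Phi|)\le C,\qquad|\nu_t(\log K)|\le F_0.$$

We first construct cut-off functions. For $M\ge1$, the function $Q=\log(1+e^MK)$ satisfies
$$(-\partial_t-\Delta+R)Q=|\na Q|^2+R(Q-1+e^{-Q})\ge|\na Q|^2-Q.$$
We integrate against $\Phi$ and use $Q\le M+K$ at time $t_0$. This gives $\int_{t_0}^{-1}\int\Phi|\na Q|^2dV_t\,dt\le CM$. Take $M=4^j$ and $\vartheta_j=\min(Q/M,1)$. Then $\vartheta_j\le C_jK$, the $\vartheta_j$ tend to $1$ uniformly on each set $\{K>c\}$ with $c>0$, and $\int\!\int\Phi|\na\vartheta_j|^2dV_t\,dt\le C4^{-j}$.

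Next we need some regularity in time. For $h\le1/2$ and $t\in[-3,-2]$ let
$$O_h(f,t)=\int\!\!\int|f(y,t-h)-f(x,t)|^2\,d\nu_{x,t;t-h}(y)\,d\nu_t(x).$$
Suppose $f$ is bounded, $K\partial_tf=\mathrm{div}(K\xi)+Kf_1$, and
$$\mathcal E(t)=\nu_t\big(|\na f|^2+|\xi|^2+|f_1|+|\na\log K|^2\big)$$
has bounded integral over $[t_0,-1]$. For real $f$ and $\tilde f=P_{t-h,s}f$, one integration by parts gives
$$\frac d{ds}\nu_s\big((f-\tilde f)^2\big)=2\nu_s\big((f-\tilde f)\Box f-|\na(f-\tilde f)|^2\big)\le C\mathcal E(s).$$
By \eqref{eqn:G2}, $O_h(f,t)\le\nu_t((f-\tilde f)^2)+2h\mathcal E(t-h)$. Hence $\int_{-3}^{-2}O_h(f,t)\,dt\le Ch$.

This applies to $\Phi$ with $\xi=\na\Phi$, and to $f=K/(1+K)$ with $\xi=-\na f$, by their equations. It applies to $b$ and $W$ with $\xi=0$. Indeed, $\Box b\le A-|\na b|^2$ bounds $\int\nu_t(|\na b|^2)dt$. Also $\partial_tb\ge-A$, and the identity $\frac d{dt}\nu_t(b)=\nu_t(\partial_tb+\langle\na b,\na\log K\rangle)$ then bounds $\int\nu_t(|\partial_tb|)dt$.

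By Chebyshev's inequality and \eqref{eqn:G2}, we can now fix a time $t\in[-3,-2]$, depending on the index, such that
\begin{gather}
\nu_t(|\na^2u|^2)\to0,\qquad\nu_t\big(|\na W|^2+|\na b|^2+|\log K|+|\log\Phi|\big)\le C,\label{eqn:T1}\\
\int\Phi|\na\vartheta_j|^2dV_t+\sum_{f}O_{4^{-j}}(f,t)\le C2^{-j}\quad\text{for all }j\ge1,\label{eqn:T2}\\
\frac1{2\ell}\int_{-\ell}^\ell\nu_t^\sigma(|\na\rho|^2)\,d\sigma\le50A.\label{eqn:T3}
\end{gather}
The sum is over $f=\Phi,\ K/(1+K),\ b,\ W$.

\smallskip
\noindent{\bf Step 3. Translated measures.} For a sequence with $|f|\le C(\Phi+K)$ put
$$I(f)=\lim_{c\searrow0}\ \lim\int_{\{K>c\}}f\,dV_t.$$
By \eqref{eqn:T1}, $I(Kf)=\lim\nu_t(f)$ for bounded $f$. By definition, $I(\Phi1_{\{K\le c\}})\to0$ as $c\to0$. So for $|f|\le C\Phi$ we have:
\begin{enumerate}
\item[(a)] $I(|f|)$ is small if $\lim\nu_t(|f|)$ is small, for a given constant $C$;
\item[(b)] $I(f)=\lim_{j\to\infty}\lim\int f\vartheta_j^2\,dV_t$;
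\item[(c)] $I(V_lf)=0$ if also $|\na f|\le C\Phi$.
\end{enumerate}
Property (c) follows from (b) by integration by parts. Indeed, $\int\vartheta_j^2|\mathrm{div}V_l|\,dV_t\le C_j\nu_t(|\na^2u|)\to0$, and the term containing $\na\vartheta_j$ is controlled by \eqref{eqn:T2}.

For integers $p\ge2$ let $f^p=\min(K,p\Phi)^{1/2}$. By \eqref{eqn:T1}, $I((f^p-\sqrt K)^2)\le C/\log p$. Moreover $f^p$ is a uniformly continuous function of $\Phi$ and $K/(1+K)$. So by \eqref{eqn:T2} and (a), we can choose $h_p$ with $I((P_{t-h_p,t}f^p-f^p)^2)\le1/p$. Define $G^p_z=\cT_{-z}f^p$, using the interval $[t-h_p,t]$. Then $I((G_0^p-\sqrt K)^2)\to0$ as $p\to\infty$. By \eqref{eqn:transl}, $G^p_z$, its $z$-derivatives and their gradients are locally bounded in $z$ by $C_p\sqrt\Phi$.

By \eqref{eqn:transl}, (a) and (c), the quantities
$$I\big((G_z^p)^2\big),\qquad I\big((G_z^p-G_z^{p'})^2\big),\qquad I\big((G_z^p)^2\,\cT_{z'-z}f_0\big)$$
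have zero derivative in $z$. Here $f_0$ is any bounded sequence at a time $t-h$. Therefore
$$\cM_z(f)=\lim_{p\to\infty}I\big((G_z^p)^2f\big)$$
exists, uniformly in $z$ and in $|f|\le1$. It is a positive functional with $\cM_z(1)=1$, and
\begin{equation}\label{eqn:Mz}
\cM_z(P_{t-h,t}f_0)=\lim\nu_t(\cT_zf_0).
\end{equation}

We claim that if $f$ is $b$, or $W$ minus a constant, then for $|z_1|\le\ell$ and $|z_2|\le\Lambda$,
\begin{equation}\label{eqn:compare}
\cM_{(z_1,0)}(f)=\lim\nu_t^{z_1}(f),\qquad|\cM_z(f)|^2\le C(\Lambda)\lim\nu_t^{z_1}(|f|^2).
\end{equation}
By (a) and \eqref{eqn:G3}, both sides are continuous under bounded convergence for the seminorm $\lim\nu_t(|\cdot|)$. So by \eqref{eqn:T2} we may assume $f=P_{t-h,t}f_0$. Along $\gamma$ we have $|\gamma'-\na u|^2\le2e$ and $q\le2e$. Hence \eqref{eqn:G4} gives
$$\frac d{d\sigma}\nu_t^\sigma\big(\cT_{(z_1-\sigma,z_2)}f_0\big)=\nu_t^\sigma\big((V_1-\partial_{z_1})\cT_{(z_1-\sigma,z_2)}f_0\big)+O\big(\sqrt{e(\sigma)}\big).$$
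The integral of the right hand side has limit zero. By \eqref{eqn:Mz}, $\cM_z(f)=\lim\nu_t^{z_1}(\cT_{(0,z_2)}f_0)$, which proves the equality in \eqref{eqn:compare}. By Step 1, $P_{t,t+1}\cT_{(0,z_2)}f_0\approx\cT_{(0,z_2)}f$, where the last translation is formed on $[t,t+1]$. The inequality in \eqref{eqn:compare} now follows from \eqref{eqn:transl} with $h=1$.

\smallskip
\noindent{\bf Step 4. A differential inequality in the plane.} Evaluating the first inequality of \eqref{eqn:hyp} on $(V_1,V_2)$ gives $\sum_l\na^2D(V_l,V_l)\le1-|V_1\rho|^2$. We have $b\le1$ and $|V_1W|^2=|V_1b|^2+\kappa^2b^2|V_1\rho|^2$. By the chain rule for bounded quasi-psh functions, it follows that
\begin{equation}\label{eqn:point}
\sum_l\na^2b(V_l,V_l)+\frac{\kappa^2}2\ge\frac12|V_1W|^2+\frac12\sum_l|V_lb|^2.
\end{equation}
Let $H=(G^p_z)^2$, and integrate \eqref{eqn:point} against $H\vartheta_j^2\,dV_t$. We write $o(1)$ for terms which vanish when we take first $\lim$ and then $j\to\infty$. The terms containing $\na V_l$ are of this type by \eqref{eqn:T1}, so
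$$\int H\vartheta_j^2\sum_l\na^2b(V_l,V_l)=-\sum_l\int\big(\vartheta_j^2\,V_lH+2H\vartheta_jV_l\vartheta_j\big)V_lb+o(1).$$
The terms containing $V_l\vartheta_j$ contribute at most $\frac12\sum_l\int H\vartheta_j^2|V_lb|^2+o(1)$, by \eqref{eqn:T2}. They are absorbed by the last term of \eqref{eqn:point}. In the other terms we use $V_lH\approx-\partial_{z_l}H$ and integrate by parts once more:
$$-\int\vartheta_j^2\,V_lH\,V_lb=\int\vartheta_j^2\,\partial_{z_l}H\,V_lb+o(1)=\partial_{z_l}^2I(Hb)+o(1).$$
In the same way $\int H\vartheta_j^2\,V_1W=\partial_{z_1}I(HW)+o(1)$. By the Cauchy-Schwarz inequality, we conclude that for large $p$,
$$(\partial_{z_1}^2+\partial_{z_2}^2)I(Hb)+\frac{\kappa^2}2I(H)\ge\frac{|\partial_{z_1}I(HW)|^2}{2I(H)}.$$

We denote the uniform limit of the functions $r$ again by $r$, and put $\beta(z_2)=\int\zeta_\ell(z_1)\cM_z(b)\,dz_1$. Integrate the last inequality against $\zeta_\ell(z_1)$, use the Cauchy-Schwarz inequality, integrate by parts in $z_1$, and let $p\to\infty$. In the sense of distributions we get
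\begin{equation}\label{eqn:ode}
\beta''\ge\frac12\Big|\int\cM_z(W)\,\partial_{z_1}\big(\zeta_\ell e^{-\ii\kappa r}\big)dz_1\Big|^2-\frac{\kappa^2}2-\frac{C(\zeta)}{\ell^2}.
\end{equation}

\smallskip
\noindent{\bf Step 5. The contradiction.} In this step, constants depend only on $A,F_0,\Lambda,\zeta$. By \eqref{eqn:G2}, \eqref{eqn:drift} and \eqref{eqn:Dbound},
$$\nu_t^\sigma\big(|\rho-r(\sigma)|^2\big)\le6\nu_t^\sigma(|\na\rho|^2)+5AF(\sigma).$$
Also $|W-e^{\ii\kappa r(\sigma)}|^2\le2\kappa^2|\rho-r(\sigma)|^2+\kappa^2D$. So by \eqref{eqn:T3}, the average of $\nu_t^\sigma(|W-e^{\ii\kappa r(\sigma)}|^2)$ over $[-\ell,\ell]$ is at most $C\kappa^2$. These functions of $\sigma$ are uniformly Lipschitz by \eqref{eqn:G2}, so the bound passes to their limit. By \eqref{eqn:compare},
$$\int\zeta_\ell(z_1)\big|\cM_z(W)-e^{\ii\kappa r(z_1)}\big|\,dz_1\le C\kappa\qquad\text{for }|z_2|\le\Lambda.$$
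Since $\int\zeta_\ell r'\ge1+\delta$, the integral in \eqref{eqn:ode} has absolute value at least $(1+\delta)\kappa-C\kappa^2-C/\ell$. We choose $\kappa$ small and then $\ell$ large, so that \eqref{eqn:ode} gives $\beta''\ge\delta\kappa^2/2$ on $(-\Lambda,\Lambda)$. But $\beta\le1$, and $\beta(0)\ge1-5A\kappa^2/2$ by \eqref{eqn:compare} and \eqref{eqn:Dbound}. Therefore
$$\frac{\delta\kappa^2\Lambda^2}4\le\frac{\beta(\Lambda)+\beta(-\Lambda)}2-\beta(0)\le\frac{5A\kappa^2}2,$$
which contradicts the choice of $\Lambda$.
\end{proof}

\subsection{The global estimate}

\begin{prop}\label{prop:lower}
If $\rho_Y$ is admissible and $x,x'\in U$, then
$$\rho_Y(\pi(x'))-\rho_Y(\pi(x))\le d:=\liminf_{t\to T}\hat d_t(x,x').$$
\end{prop}
\begin{proof}
Choose $t_i\to T$ along which the lower limit is attained. Fix $a,\delta\in(0,1)$ and $F_0\ge1$, and put $\rho=\sqrt{1-a}\,\pi^*\rho_Y$. Let $A$ and $D$ be given by Lemma \ref{lem:D}, and $\ell,\ep_0$ by Proposition \ref{prop:local}.

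Let $\ep\in(0,1)$. By the definition of $d$, Corollary \ref{cor:regular} and \eqref{eqn:conc}, we can fix $s_*\in(-s_a,0)$ so close to $0$ that, for all large $i$,
$$d^i_{s_*}(x,x')\ge d-\ep,\qquad\nu_{y,0;s_*}\big(d^i_{s_*}(y,\cdot)\big)\le\ep\quad\text{for }y=x,x'.$$
The function $u=P_{s_*,s}\big(d^i_{s_*}(x,\cdot)\big)$ has $|\na u|\le1$ and $u(x',0)-u(x,0)\ge d-3\ep$. Let $\gamma:[0,L]\to U$ be a smooth unit speed path for $g^i_0$ from $x$ to $x'$, with $L\le d+2\ep$. Then $\int_0^Le\le5\ep$.

For $\tau>0$, define $F$ and $r$ along $\gamma$ as before, with $F$ the integral and $r$ the average over the time interval $[-4\tau,-\tau]$. Let $j_0$ be large. By \eqref{eqn:fisher}, the sum of the functions $F$ over $\tau=4^{-j}$, $j_0\le j<2j_0$, is at most $Cj_0$. So for one such $\tau$ we have $\int_0^LF\le CL$. For large $i$ we also have $D(\cdot,0)\le\tau$. Then $\tau^{-1}g^i_{\tau t}$, $\tau^{-1}D$ and $\tau^{-1/2}\rho$ satisfy \eqref{eqn:hyp}, and $\tau^{-1/2}u$ has gradient at most $1$. The quantities $e$, $F$ and $r'$ are invariant under this rescaling.

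We apply Proposition \ref{prop:local} to each subarc of half-length $\ell\sqrt\tau$. By Chebyshev's inequality, its hypotheses hold except for centres in a set of measure at most $C(\ep/\ep_0+L/F_0)$. On that set and near the endpoints we use $|r'|^2\le2A$. Integrating over the centres, we obtain
$$r(L)-r(0)\le(1+\delta)L+C\sqrt A\Big(\frac\ep{\ep_0}+\frac L{F_0}+\ell\sqrt\tau\Big).$$
By \eqref{eqn:conc} and the continuity of $\rho_Y$, the left hand side tends to $\rho(x')-\rho(x)$ as $j_0\to\infty$, uniformly in $i$. We let $j_0\to\infty$, then $\ep\to0$, and finally $F_0\to\infty$, $\delta\to0$ and $a\to0$.
\end{proof}

\section{Convergence of the K\"ahler-Ricci flow}

In this section we complete the proofs of the results stated in the introduction.

\begin{proof}[Proof of Theorems \ref{thm:1} and \ref{thm:2}]
The assertions about $\varphi_Y$ and $\omega_Y$ in Theorem \ref{thm:1} are contained in Corollaries \ref{cor:schwarz} and \ref{cor:regular}.

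Fix $x\in U$ and $t_i\to T$. By \eqref{eqn:equi} and the Arzel\`a-Ascoli argument, a subsequence of $\rho_i=\hat d_{t_i}(x,\cdot)$ converges uniformly to $\pi^*\rho$ with $\rho\in C^0(Y)$. We have $\dd{\rho_i}\le\omega^i_0\to\omega_Y$, so $\rho$ is admissible by weak lower semicontinuity. Together with Proposition \ref{prop:lower}, this gives
$$\lim_{t\to T}\hat d_t(x,x')=d_{\omega_Y}(\pi(x),\pi(x'))\qquad\text{for }x,x'\in U.$$
By \eqref{eqn:equi} and the density of $\pi(U)$, the admissible functions have a common modulus of continuity. So $d_{\omega_Y}$ is finite and continuous on $Y\times Y$, and by \eqref{eqn:equi} again the convergence is uniform on $X\times X$. Since $\omega_Y\ge c\theta_Y$, a small multiple of any smooth function is admissible, so $d_{\omega_Y}$ separates points. As $Y$ is compact, $d_{\omega_Y}$ induces its topology.

It remains to identify $(Y,d_{\omega_Y})$ with the completion of $Y^\circ$ when $T=\infty$. On $Y^\circ$, $d_{\omega_Y}$ is at most the path distance. For the converse it suffices to show that every bounded function $\rho$ on $Y^\circ$ with $|\na\rho|_{\omega_Y}\le1$ extends continuously to $Y$, since it is then admissible.

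Let $y_i,y_i'\in Y^\circ$ tend to $y_0$, and choose $x_i,x_i'\in U$ above them. By \eqref{eqn:conc} and the continuity of $\rho$ on $Y^\circ$, there are $s_i\nearrow0$ such that
$$|\nu_{x_i,0;s_i}(\rho)-\rho(y_i)|+|\nu_{x_i',0;s_i}(\rho)-\rho(y_i')|\le1/i$$
for every choice of large $t_i$. Choose $t_i\to\infty$ so fast that the function of Lemma \ref{lem:D}, with $a=1/2$, satisfies $D(\cdot,0)\le|s_i|$. By Lemma \ref{lem:MP}, the hypothesis of Lemma \ref{lem:morrey} holds on $[-1/k,s_i]$ with a uniform constant. This lemma and \eqref{eqn:W1} in Case I give
$$\limsup_{i\to\infty}|\rho(y_i)-\rho(y_i')|\le Ck^{-1/2}\log k.$$
Letting $k\to\infty$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:MMP}]
The minimal model program with scaling terminates, by \cite{BCHM} in case (1) and by \cite{Bi} in case (2). In case (2), the last variety is a minimal model. It is crepant birational to the given good one, so its canonical class is semi-ample. On the last variety the flow of \cite{ST2} is a K\"ahler-Ricci flow in the sense of Definition \ref{defn:flow}, once the origin of time is moved past the last surgery. So Theorem \ref{thm:1} or Theorem \ref{thm:2} applies. The final assertion is the existence of minimal models together with the abundance theorem in dimensions two and three.
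\end{proof}

\begin{thebibliography}{CCHSTT}
\bibitem[Am]{Am} F. Ambro, {\em The moduli b-divisor of an lc-trivial fibration}, Compos. Math. 141 (2005).
\bibitem[AGS]{AGS} L. Ambrosio, N. Gigli and G. Savar\'e, {\em Metric measure spaces with Riemannian Ricci curvature bounded from below}, Duke Math. J. 163 (2014).
\bibitem[Ba]{Ba} R. Bamler, {\em Entropy and heat kernel bounds on a Ricci flow background}, arXiv:2008.07093; {\em Structure theory of non-collapsed limits of Ricci flows}, arXiv:2009.03243.
\bibitem[BBEGZ]{BBEGZ} R. Berman, S. Boucksom, P. Eyssidieux, V. Guedj and A. Zeriahi, {\em K\"ahler-Einstein metrics and the K\"ahler-Ricci flow on log Fano varieties}, J. Reine Angew. Math. 751 (2019).
\bibitem[BBGZ]{BBGZ} R. Berman, S. Boucksom, V. Guedj and A. Zeriahi, {\em A variational approach to complex Monge-Amp\`ere equations}, Publ. Math. IH\'ES 117 (2013).
\bibitem[Bi]{Bi} C. Birkar, {\em Existence of log canonical flips and a special LMMP}, Publ. Math. IH\'ES 115 (2012).
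\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon and J. McKernan, {\em Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).
\bibitem[BG]{BG} S. Boucksom and V. Guedj, {\em Regularizing properties of the K\"ahler-Ricci flow}, Lecture Notes in Math. 2086, Springer, 2013.
\bibitem[CC]{CC} J. Cheeger and T. Colding, {\em Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. 144 (1996).
\bibitem[CW]{CW} X. Chen and Y. Wang, {\em Bessel functions, heat kernel and the conical K\"ahler-Ricci flow}, J. Funct. Anal. 269 (2015).
\bibitem[CCHSTT]{CCHSTT} Y. Chen, S.-K. Chiu, M. Hallgren, G. Sz\'ekelyhidi, T. D. T\^o and F. Tong, {\em On K\"ahler-Einstein currents}, arXiv:2502.09825.
\bibitem[CGZ]{CGZ} D. Coman, V. Guedj and A. Zeriahi, {\em Extension of plurisubharmonic functions with growth control}, J. Reine Angew. Math. 676 (2013); {\em On the extension of quasiplurisubharmonic functions}, Anal. Math. 48 (2022).
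\bibitem[Del]{Del} H. Delin, {\em Pointwise estimates for the weighted Bergman projection kernel in $\mathbb C^n$, using a weighted $L^2$ estimate for the $\bar\partial$ equation}, Ann. Inst. Fourier 48 (1998).
\bibitem[De1]{De1} J.-P. Demailly, {\em Estimations $L^2$ pour l'op\'erateur $\bar\partial$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete}, Ann. Sci. \'Ecole Norm. Sup. 15 (1982).
\bibitem[De2]{De2} J.-P. Demailly, {\em On the Ohsawa-Takegoshi-Manivel $L^2$ extension theorem}, Progr. Math. 188, Birkh\"auser, 2000.
\bibitem[DGG]{DGG} E. Di Nezza, V. Guedj and H. Guenancia, {\em Families of singular K\"ahler-Einstein metrics}, J. Eur. Math. Soc. 25 (2023).
\bibitem[Di]{Di} S. Dinew, {\em An inequality for mixed Monge-Amp\`ere measures}, Math. Z. 262 (2009).
\bibitem[DS]{DS} T.-C. Dinh and N. Sibony, {\em Decay of correlations and the central limit theorem for meromorphic maps}, Comm. Pure Appl. Math. 59 (2006).
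\bibitem[EGZ1]{EGZ1} P. Eyssidieux, V. Guedj and A. Zeriahi, {\em Singular K\"ahler-Einstein metrics}, J. Amer. Math. Soc. 22 (2009).
\bibitem[EGZ2]{EGZ2} P. Eyssidieux, V. Guedj and A. Zeriahi, {\em Convergence of weak K\"ahler-Ricci flows on minimal models of positive Kodaira dimension}, Comm. Math. Phys. 357 (2018).
\bibitem[FG]{FG} O. Fujino and Y. Gongyo, {\em On canonical bundle formulas and subadjunctions}, Michigan Math. J. 61 (2012).
\bibitem[GT]{GT} V. Guedj and T. D. T\^o, {\em K\"ahler families of Green's functions}, arXiv:2405.17232.
\bibitem[GPSS]{GPSS} B. Guo, D. H. Phong, J. Song and J. Sturm, {\em Sobolev inequalities on K\"ahler spaces}, arXiv:2311.00221.
\bibitem[GS]{GS} B. Guo and J. Song, {\em Schauder estimates for equations with cone metrics, II}, arXiv preprint, 2018.
\bibitem[GSS]{GSS} B. Guo, J. Song and J. Sturm, {\em Ricci entropy, RCD structures and K\"ahler spaces}, arXiv:2609.28986.
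\bibitem[HJ]{HJ} M. Hallgren and W. Jian, {\em Tangent flows of K\"ahler metric flows}, J. Reine Angew. Math. 805 (2023).
\bibitem[HN]{HN} H.-J. Hein and A. Naber, {\em New logarithmic Sobolev inequalities and an $\ep$-regularity theorem for the Ricci flow}, Comm. Pure Appl. Math. 67 (2014).
\bibitem[JS]{JS} W. Jian and J. Song, {\em Type I estimates for the K\"ahler-Ricci flow II}, arXiv:2610.22941.
\bibitem[LTZ]{LTZ} M.-C. Lee, V. Tosatti and J. Zhang, {\em Gromov-Hausdorff limits of immortal K\"ahler-Ricci flows}, arXiv:2602.19913.
\bibitem[Li]{Li} Yang Li, {\em On collapsing Calabi-Yau fibrations}, J. Differential Geom. 117 (2021).
\bibitem[LZ]{LZ} Yu Li and J. Zhang, {\em Scalar curvature bounds and tangent cones for K\"ahler-Ricci shrinkers}, arXiv:2610.05643.
\bibitem[Ru]{Ru} Y. Rubinstein, {\em Some discretizations of geometric evolution equations and the Ricci iteration on the space of K\"ahler metrics}, Adv. Math. 218 (2008).
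\bibitem[SSW]{SSW} J. Song, G. Sz\'ekelyhidi and B. Weinkove, {\em The K\"ahler-Ricci flow on projective bundles}, Int. Math. Res. Not. (2013).
\bibitem[ST1]{ST1} J. Song and G. Tian, {\em Canonical measures and K\"ahler-Ricci flow}, J. Amer. Math. Soc. 25 (2012).
\bibitem[ST2]{ST2} J. Song and G. Tian, {\em The K\"ahler-Ricci flow through singularities}, Invent. Math. 207 (2017).
\bibitem[STZ]{STZ} J. Song, G. Tian and Z. Zhang, {\em Collapsing behavior of Ricci-flat K\"ahler metrics and long time solutions of the K\"ahler-Ricci flow}, arXiv:1904.08345.
\bibitem[Sz]{Sz} G. Sz\'ekelyhidi, {\em Gromov-Hausdorff limits of collapsing Calabi-Yau fibrations}, arXiv preprint, 2025.
\bibitem[Wa]{Wa} Y. Wang, {\em On the $C^{2,\alpha}$ regularity of the complex Monge-Amp\`ere equations}, Math. Res. Lett. 19 (2012).
\bibitem[Zh]{Zh} Q. S. Zhang, {\em Some gradient estimates for the heat equation on domains and for an equation by Perelman}, Int. Math. Res. Not. (2006).
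\end{thebibliography}

\end{document}
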